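\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bff}{\mathbf f}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A general Kazhdan--Lusztig correspondence]{Module Categories of Vertex Operator Algebras and Quantum Groups: a General Kazhdan--Lusztig Correspondence}
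\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kazhdan--Lusztig correspondence for a general class of vertex operator algebras, assuming neither semisimplicity nor a free field realization. Let $V$ be strongly finitely generated, with a generically reduced associated scheme. Let $\cC$ be a finitely generated rigid tensor category of $C_1$-cofinite modules on whose generic fibres $L_{-1}$ acts semisimply. From these data we construct a lattice, a braided Hopf algebra $B$ graded by it, and a surjective braided tensor functor from $\cC$ to the weight modules of the quantum double of $B$. The functor is an equivalence when $\cC$ has no nontrivial transparent objects. Under an irrationality condition, the double is the Drinfeld--Jimbo quantum group of a reductive group. The proof extracts the quantum group from the asymptotics of correlation functions in a constant background.
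\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
In many two-dimensional conformal field theories, the braiding of chiral fields is governed by a quantum group that is not visible in the chiral algebra \cite{MoRe}. For a vertex operator algebra (VOA), the precise form of this statement is a \emph{Kazhdan--Lusztig correspondence}: a braided equivalence between a category of its modules and a category of quantum group modules. The model case is that of affine Lie algebras \cite{KL}. The examples raise two general questions. Why does a quantum group appear, and how can it be found from the VOA?

\subsection{Relation to previous work}
Our starting point is Koshida's correspondence \cite{Ko} between the Virasoro VOA at generic central charge and two copies of quantum $\mathfrak{sl}_2$. It rests on a comparison of $6j$-symbols carried out in \cite{KK}. Correspondences are also known for the triplet algebras \cite{GN}, for simply laced $W$-algebras at irrational level \cite{CDN}, and for $\mathfrak{osp}_{1|2n}$ at irrational level \cite{CMY}, among others. Each of these results treats a given family of VOAs and a quantum group known in advance. Here we construct the quantum group from the VOA.

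\subsection{Overview of the results}
Let $V=\bigoplus_{n\ge0}V_n$ be a VOA with $V_0=\C\mathbf 1$, and let $R=V/C_2(V)$. Throughout, we assume that \emph{$R$ is finitely generated and has a minimal prime $\mathfrak p$ such that $\K=R_{\mathfrak p}$ is a field.} The second condition holds whenever $R$ is reduced, for instance when $V$ is freely generated.

For a $C_1$-cofinite module $W$, the \emph{generic fibre} $\K\otimes_R W/C_2(W)$ is finite-dimensional over $\K$, and $L_{-1}$ acts $\K$-linearly on it. We call $W$ \emph{separable} if this action is semisimple, and we call its eigenvalues in $\overline\K$ the \emph{weights} of $W$. This is the analogue of being a weight module, and it can be read off from null vectors. For example, a Virasoro highest weight module with the null vector $(L_{-1}^2-tL_{-2})w$, $t\neq0$, is separable with weights in $\{\pm\sqrt{t\omega}\}$.

By a \emph{tensor category of $V$-modules} we mean a full subcategory $\cC$ of the $C_1$-cofinite modules that contains $V$, is closed under finite sums, subquotients and the fusion product $\boxtimes$, and is locally finite and rigid \cite{EGNO}. It is \emph{generated} by $W_1,\dots,W_m$ if every object is a subquotient of a finite sum of fusion products of these. An object is \emph{transparent} if its double braiding with every object of $\cC$ is the identity. We write $X^{\tr}$ for the largest transparent subobject of $X$.

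On the quantum group side, $\cZ(B)$ denotes the category of finite-dimensional weight modules of the quantum double of a braided Hopf algebra $B$; see Section~\ref{s:qg}.

\begin{thm}\label{main}
Let $\cC$ be a finitely generated tensor category of separable $V$-modules. The weights of its objects form a lattice $\Lambda$, with a symmetric bilinear form $b$ given by \eqref{b}. Put $q=e^{\pi ib}$. There are a finitely generated connected Hopf algebra $B$ in $\mathrm{Vec}_\Lambda^q$ and an exact faithful braided tensor functor
\[
\Phi\colon\cC\to\cZ(B)
\]
with the following properties.
\begin{enumerate}
\item $\Phi(X)$ is the fibre of $X/C_2(X)$ at a fixed very general point of $\operatorname{Spec}R/\mathfrak p$, graded by the eigenvalues of $L_{-1}$.
\item Every object of $\cZ(B)$ is a subquotient of some $\Phi(X)$.
\item $\Hom(\Phi X,\Phi Y)\cong\Phi\bigl((Y\boxtimes X^*)^{\tr}\bigr)_0$.
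\item If every transparent object of $\cC$ is a direct sum of copies of $V$, then $\Phi$ is an equivalence.
\end{enumerate}
\end{thm}

In case (4), simple modules are therefore determined by their highest weights, and the character map embeds the Grothendieck ring of $\cC$ in $\Z[\Lambda]$. The next theorem identifies $B$ in two opposite regimes.

\begin{thm}\label{ident}
Keep the setting of Theorem~\ref{main}, and let $W_1,\dots,W_m$ generate $\cC$.
\begin{enumerate}
\item Suppose that $b(\lambda-\mu,\lambda-\mu)\notin\Q$ whenever $\lambda\ne\mu$ are weights of the same $W_k$. Then $\Lambda$ is the character lattice of a connected reductive group $G$, and $\cZ(B)$ is the Drinfeld--Jimbo category $\cC_G(q)$.
\item Suppose that $\dim B<\infty$. Then $B$ is a Nichols algebra of diagonal type.
\end{enumerate}
\end{thm}

For the Virasoro VOA, the condition in (1) is the condition $t\notin\Q$ of \cite{Ko}. If there are no nontrivial transparent objects, then in (1) the semisimplicity and the fusion rules of $\cC$ are conclusions. Case (2) gives the form of correspondence expected in logarithmic conformal field theory \cite{ST,Le}.

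Rigidity is a hypothesis here. By a theorem of McRae \cite{Mc}, it holds, together with local finiteness, whenever $V$ is simple and self-contragredient and its $C_1$-cofinite modules are closed under contragredients. Some further hypothesis is necessary, since the Ising category has no fibre functor; for the Ising VOA, the assumption on $R$ fails. We do not classify the Hopf algebras $B$ outside the two regimes of Theorem~\ref{ident}.

\subsection{Relation to other works}
The closest general results are those of Creutzig, Lentner and Rupert \cite{CLR} and Lentner \cite{Le}. They obtain equivalences with categories $\cZ(B)$ from a given free field realization, under further assumptions. We use no such realization.

The fibre of $W/C_2(W)$ at the origin is Nahm's special subspace \cite{Na}, on which Huang's differential equations \cite{H05} are based. Moving away from the origin creates an irregular singularity at infinity. The idea that such a singularity produces an $R$-matrix is due to Gaiotto and Witten for Virasoro blocks \cite{GW}, and to Toledano Laredo and Xu for the Knizhnik--Zamolodchikov equations \cite{TL,TLX,Xu}. Section~\ref{s:fibre} carries this idea out without knowing the equations. In Section~\ref{s:dual} we use Radford's idea of taking the legs of an $R$-matrix \cite{Ra}, a filtration argument of Brown and Goodearl \cite{BG}, and a freeness argument of Skryabin \cite{Sk}. Theorem~\ref{ident}(1) is in the spirit of \cite{Ro,AS}, and Theorem~\ref{ident}(2) is an application of Angiono's theorem \cite{An}.

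\medskip\noindent\textbf{Organization of the paper.}
Sections~\ref{s:qg} and~\ref{s:voa} fix conventions on quantum groups and on VOA modules. Section~\ref{s:weights} constructs $\Lambda$ and $b$. Section~\ref{s:fibre} makes the fibre a tensor functor and computes the shape of its braiding. Section~\ref{s:dual} proves the two theorems, and Section~\ref{s:ex} gives examples.

\section{Quantum groups}\label{s:qg}

\subsection{Quantum doubles}
Let $\Lambda$ be a lattice, ordered by an injective homomorphism $\hgt\colon\Lambda\to\mathbb R$, and let $q$ be a symmetric bicharacter on it. On a tensor product of $\Lambda$-graded spaces, let $P$ be the flip and put $Q(x\otimes y)=q(|x|,|y|)\,x\otimes y$. The category of graded spaces with the braiding $PQ$ is denoted by $\mathrm{Vec}_\Lambda^q$. The group $\mathbb T=\Hom(\Lambda,\C^\times)$ acts on graded spaces and contains the elements $K_\nu=q(\nu,-)$.

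Let $B=\bigoplus_{\nu\ge0}B_\nu$ be a finitely generated Hopf algebra in $\mathrm{Vec}_\Lambda^q$ that is \emph{connected}, meaning $B_0=\C$. Let $B^\vee$ be its graded dual. Choose homogeneous dual bases $u_k$, $u^k$, and put
\[
\Theta=\sum_ku_k\otimes u^k=\sum_{\nu\ge0}\Theta_\nu,\qquad \Theta_\nu\in B_\nu\otimes B^\vee_{-\nu}.
\]
We choose conventions so that the Hopf algebras $H^+=B\rtimes\C\mathbb T$ and $H^-=B^\vee\rtimes\C\mathbb T$ have the coproducts
\begin{equation}\label{cop}
\Delta(u)=\sum_{k,l}\langle u,u^ku^l\rangle\,u_k\otimes K_{|u_k|}u_l,\qquad
\Delta(v)=\sum_{k,l}\langle u_ku_l,v\rangle\,K_{-|u_k|}u^l\otimes u^k
\end{equation}
for $u\in B$, $v\in B^\vee$. Conversely, two connected graded algebras in duality arise in this way as soon as \eqref{cop} makes $H^\pm$ bialgebras.

An object of $\cZ(B)$ is a finite-dimensional graded space $Y$ with graded actions of $B$ and $B^\vee$ such that $PQ\Theta\colon M\otimes Y\to Y\otimes M$ is $B$-linear for every finite-dimensional graded $B$-module $M$. These objects form a braided tensor category with braiding $PQ\Theta$. They are the Yetter--Drinfeld modules of $B$, or equivalently the weight modules of its quantum double \cite{Ma}. The double is spanned by the products $vu$ with $v\in H^-$ and $u\in H^+$.

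\subsection{Nichols algebras and Drinfeld--Jimbo categories}\label{s:dj}
An element of $B$ or $B^\vee$ is \emph{decomposable} if it lies in the square of the augmentation ideal. For $\alpha>0$, elements $E\in B_\alpha$ and $F\in B^\vee_{-\alpha}$ are \emph{primitive} if they are orthogonal to the decomposable elements. Equivalently,
\[
\Delta(E)=E\otimes K_\alpha+1\otimes E,\qquad \Delta(F)=F\otimes1+K_{-\alpha}\otimes F.
\]
The Hopf algebra $B$ is a \emph{Nichols algebra} if both $B$ and $B^\vee$ are generated by primitive elements. It is then the quotient of a free algebra by the radical of the pairing, so it is determined by the degrees of its generators.

Let $G$ be a connected reductive group with character lattice $\Lambda$ and simple roots $\alpha_i>0$. Suppose that no $q_i=q(\alpha_i,\alpha_i)$ is a root of unity, and that
\begin{equation}\label{cartan}
q(\alpha_i,\lambda)^2=q_i^{\alpha_i^\vee(\lambda)},\qquad\lambda\in\Lambda.
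\end{equation}
By a theorem of Lusztig and Rosso, the Nichols algebra with one generator in each degree $\alpha_i$ is presented by the quantum Serre relations; see \cite{Ro} and \cite[Section~2]{AS}. We write $\cC_G(q)$ for its category $\cZ(B)$. This is the category of weight modules of the Drinfeld--Jimbo quantum group of $G$, with one parameter for each simple factor and with the Cartan part of the braiding given by $q$. It is semisimple, and its simple objects have Weyl's characters \cite{ARS}.

\section{Category of modules for a VOA}\label{s:voa}

Modules are grading-restricted generalized modules, and we write $Y(a,x)=\sum a_{(n)}x^{-n-1}$. The space $C_1(W)$ is spanned by the $a_{(-1)}w$ with $a\in V_{>0}$, and $C_2(W)$ by all $a_{(-2)}w$. We denote conformal weights by $\wt$. A $C_1$-cofinite module is finitely generated. Hence its conformal weights lie in finitely many sets $h+\Z_{\ge0}$, and intertwining operators among such modules contain bounded powers of the logarithm.

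Huang \cite[Theorem~1.2]{H25} proved that the $C_1$-cofinite modules carry the vertex tensor structure of \cite{HLZ}. We use the following description of it. There is a universal intertwining operator $\cY$ of type $\binom{W_1\boxtimes W_2}{W_1\ W_2}$, and its coefficients span $W_1\boxtimes W_2$. The unit isomorphisms send $\cY(\mathbf 1,x)w$ to $w$ and $\cY(w,x)\mathbf 1$ to $e^{xL_{-1}}w$. The associativity isomorphism and the braiding are determined by
\begin{gather}
\mathcal A\,\cY(\cY(w_1,z_1-z_2)w_2,z_2)w_3=\cY(w_1,z_1)\cY(w_2,z_2)w_3,\label{assoc}\\
c\,\cY(w_1,x)w_2=e^{xL_{-1}}\cY(w_2,e^{\pi i}x)w_1.\label{braid}
\end{gather}
In \eqref{assoc} we take $z_1>z_2>z_1-z_2>0$ and real logarithms. Both sides converge absolutely after projection to any one conformal weight space.

The space $R$ is a Poisson algebra with product $a_{(-1)}a'$ and bracket $\{a,a'\}=a_{(0)}a'$. For a $C_1$-cofinite module $W$, the quotient $\overline W=W/C_2(W)$ is a finitely generated $R$-module, with $a$ acting by $a_{(-1)}$. The operator $a_{(0)}$ acts on $\overline W$ and satisfies the Leibniz rule over the derivation $\{a,-\}$. The operator $L_{-1}$ is $R$-linear on $\overline W$ and commutes with every $a_{(0)}$.

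\section{Generic fibres and weights}\label{s:weights}

\subsection{The choice of a point}
For a closed point $\chi\colon R\to\C$, let $\mathfrak m=\ker\chi$ and let $\widehat R$ be the completion at $\mathfrak m$. We also regard $\chi$ as a functional on $V$. It vanishes on $L_{-1}V$.

\begin{lem}\label{point}
Given countably many separable modules, there is a smooth closed point $\chi$ of $\operatorname{Spec}R$ such that the group $\Lambda$ generated by their weights embeds in $\widehat R$, and:
\begin{enumerate}
\item $\widehat R\otimes_R\overline W=\bigoplus_{\lambda\in\Lambda}\ker(L_{-1}-\lambda)$ for each of the given modules $W$;
\item $\lambda\mapsto\im\lambda(\chi)$ is injective on $\Lambda$;
\item $\{a,\lambda\}=0$ for all $a\in R$ and $\lambda\in\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth point $\chi$ on the component of $\mathfrak p$ near which each $\overline W$ is free. We also require that the minimal polynomial over $\K$ of each nonzero element of $\Lambda$ is regular at $\chi$, with nonzero discriminant and constant term there. This excludes countably many proper closed subsets.

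By Hensel's lemma these polynomials split over $\widehat R$. Thus $\K(\Lambda)$ embeds in the fraction field of $\widehat R$, and the nonzero elements of $\Lambda$ become units of $\widehat R$. The product of the $L_{-1}-\lambda$ over the distinct weights of $W$ kills $\widehat R\otimes\overline W$, which gives (1).

Since $L_{-1}$ has degree one, moving $\chi$ by the grading action of $s\in\C^\times$ multiplies all the values $\lambda(\chi)$ by $s$. A general $s$ gives (2).

Finally, $L_{-1}$ commutes with $a_{(0)}$, so $\{a,-\}$ kills the traces of the powers of $L_{-1}$ on a generic fibre. It therefore kills the weights, which are algebraic over the field generated by these traces.
\end{proof}

We call a module \emph{split} if it satisfies (1). Finite sums and quotients of split modules are split.

Let $\cC$ be as in Theorem~\ref{main}. It is the union of countably many subcategories, each consisting of the subquotients of the multiples of a single object. Each of these has a projective generator \cite[Proposition~2.14]{De}. We apply Lemma~\ref{point} to these generators and to the simple objects. Then \emph{every object of $\cC$ is split.}

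Let $C_\chi(W)$ and $C^2_\chi(W)$ be the preimages in $W$ of $\mathfrak m\overline W$ and $\mathfrak m^2\overline W$. Thus $C_\chi(W)$ is spanned by the $a_{(-1)}w$ with $\chi(a)=0$. The space $C^2_\chi(W)$ is spanned by $C_2(W)$ and the $a_{(-1)}w$ with $\chi(a)=0$ and $w\in C_\chi(W)$. Define
\[
\cF(W)=W/C_\chi(W).
\]
This is a right exact functor to finite-dimensional spaces, and $\cF(V)=\C$. For split $W$ we have $\cF(W)=\bigoplus_\lambda\cF(W)_\lambda$, where $L_{-1}$ acts on $\cF(W)_\lambda$ by $\lambda(\chi)$. In numerical formulas we write $\lambda$ for $\lambda(\chi)$, and we order $\Lambda$ by $\hgt\lambda=\im\lambda$.

\subsection{The bilinear form}
Choose $\ell^\lambda\in V$, additive in $\lambda$, whose image in $\widehat R$ is congruent to $\lambda$ modulo $\mathfrak m^3$. Put
\begin{equation}\label{b}
b(\lambda,\mu)=\chi\bigl(\ell^\lambda_{(1)}\ell^\mu\bigr).
\end{equation}
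This form is symmetric, by skew-symmetry and $\chi(L_{-1}V)=0$. Call $e\in W$ \emph{adapted of weight $\mu$} if
\begin{equation}\label{adapted}
L_{-1}e-\ell^\mu_{(-1)}e\in C_\chi^2(W).
\end{equation}
If $W$ is split, every element of $\cF(W)_\mu$ has an adapted lift.

\begin{lem}\label{zero}
For split $W$, the operator $\ell^\lambda_{(0)}$ preserves $C_\chi(W)$ and acts on $\cF(W)_\mu$ by the scalar $b(\lambda,\mu)$.
\end{lem}

\begin{proof}
Write $\ell=\ell^\lambda$, and let $\equiv$ denote congruence modulo $C_\chi(W)$. By Lemma~\ref{point}(3), the image of $\ell_{(0)}a$ in $R$ lies in $\mathfrak m^2$ for every $a\in V$. In particular $\ell_{(0)}$ preserves $C_\chi(W)$. It commutes with $L_{-1}$, so it preserves $\cF(W)_\mu$.

The zero mode of any vector with image in $\mathfrak m^2$ maps $W$ into $C_\chi(W)$. This follows from $(L_{-1}a)_{(0)}=0$ and
\[
(a_{(-1)}a')_{(0)}=\sum_{i\ge0}\bigl(a_{(-1-i)}a'_{(i)}+a'_{(-1-i)}a_{(i)}\bigr).
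\]
The identity $[\ell_{(1)},a_{(-1)}]=(\ell_{(0)}a)_{(0)}+(\ell_{(1)}a)_{(-1)}$ therefore gives
\[
\ell_{(1)}a_{(-1)}w\equiv\chi(a)\,\ell_{(1)}w+\chi(\ell_{(1)}a)\,w.
\]
Since $\chi(\ell_{(1)}L_{-1}a)=\chi(\ell_{(0)}a)=0$, it follows that $\ell_{(1)}$ maps $C^2_\chi(W)$ into $C_\chi(W)$. Applying $\ell_{(1)}$ to \eqref{adapted}, we obtain
\[
(L_{-1}-\mu)\,\ell_{(1)}e+\ell_{(0)}e\equiv b(\lambda,\mu)\,e.
\]
Now project to $\cF(W)_\mu$.
\end{proof}

\section{The fibre functor}\label{s:fibre}

The aim of this section is the following statement.

\begin{thm}\label{fibre}
For $\cC$ as in Theorem~\ref{main}, $\cF$ is an exact faithful tensor functor from $\cC$ to $\Lambda$-graded spaces. It takes the braiding to $PQ\Theta$, where $\Theta=1+\sum_{\nu>0}\Theta_\nu$ and $\Theta_\nu$ has degree $\nu$ in the first factor and $-\nu$ in the second.
\end{thm}

\subsection{Blocks}
Write $z_{jk}=z_j-z_k$, $r(z)=\min_j\re z_{j,j+1}$ and $T=\{z\in\C^n: r(z)>0\}$. A \emph{block} for $C_1$-cofinite modules $W_1,\dots,W_n$ is a linear map $f$ from $W_1\otimes\dots\otimes W_n$ to the holomorphic functions on $T$ such that
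\begin{align}
f(\dots L_{-1}w_j\dots)&=\partial_jf(w),\label{B1}\\
f(\dots a_{(-1)}w_j\dots)&=\chi(a)f(w)+\sum_{k\ne j}\sum_{m\ge0}z_{jk}^{-m-1}f(\dots a_{(m)}w_k\dots).\label{B2}
\end{align}
These are the Ward identities for correlation functions in which the field $a$ tends to $\chi(a)$ at infinity. Let $\cS$ be the space of blocks. We need only $n\le3$.

Choose graded complements of the $C_1(W_j)$, and let $g$ run through a homogeneous basis of their tensor product. For homogeneous $w$, induction on conformal weight using \eqref{B2} gives
\begin{equation}\label{red}
f(w)=\sum_gp_{w,g}\,f(g).
\end{equation}
Here $p_{w,g}$ is a polynomial in the $z_{jk}^{-1}$ of degree at most $\wt w-\wt g$, independent of $f$. It vanishes unless $\wt w-\wt g\in\Z_{\ge0}$.

Thus the quotient $\mathcal M$ of $\C[z_j,z_{jk}^{-1}]\otimes W_1\otimes\dots\otimes W_n$ by the relations \eqref{B2} is finitely generated. The operator $\partial_k+L_{-1}^{(k)}$ commutes with the relation for $(a,j)$ if $k\ne j$. For $k=j$, the commutator is the relation for $(L_{-1}a,j)$. So $\mathcal M$ has a flat connection and is an algebraic vector bundle, and $\cS$ is the space of horizontal sections of its dual. In particular, a block is determined by its values at one point, and a local solution of \eqref{B1} and \eqref{B2} extends to a block.

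We will use Frobenius's convergence theorem in the following form. \emph{Let $A(s)=\sum A_is^i$ be holomorphic for $|s|<\rho$, with values in the bounded operators on a Banach space. Suppose that a formal solution of $s\,c'=A(s)c$ is a finite sum of series $s^h(\log s)^l\sum_{k\ge0}c_ks^k$. Then it converges absolutely for $0<|s|<\rho$.} Indeed, after collecting the powers of $\log s$, the recursion gives $\|c_k\|\le Ck^{-1}\sum_{i\ge1}\|A_i\|\,\|c_{k-i}\|$ for large $k$.

\begin{lem}\label{sew}
Let $f$ be a block in which $W_j\boxtimes W_{j+1}$ sits at the point $z_{j+1}$. The series
\[
f(\dots\cY(w_j,y)w_{j+1}\dots),\qquad y=z_{j,j+1},
\]
converges when $|y|$ is smaller than the distance from $z_{j+1}$ to the other points of $f$. It defines a block $\cY_j^*f$.
\end{lem}

\begin{proof}
The series satisfies \eqref{B1} and \eqref{B2} formally, with the coefficients expanded in powers of $y$. This follows from \eqref{B2} for $f$ and the vectors $L_{-1}^ia$, together with the identities
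\begin{gather*}
[a_{(m)},\cY(w,y)]=\sum_{i\ge0}\tbinom miy^{m-i}\cY(a_{(i)}w,y),\qquad \cY(L_{-1}w,y)=\partial_y\cY(w,y),\\
\cY(a_{(-1)}w,y)=\sum_{i\ge0}y^ia_{(-1-i)}\cY(w,y)+\sum_{m\ge0}y^{-m-1}\cY(w,y)a_{(m)}.
\end{gather*}
Multiply the series attached to each $g$ by $y^{\wt g}$. By the degree bound in \eqref{red}, the resulting vector satisfies an equation $y\,c'=A(y)c$ with $A$ holomorphic in the stated disc. Apply Frobenius's theorem in the space of continuous functions on a compact set of positions of the points of $f$.
\end{proof}

A functional $\theta\in\cF(W)^*$ gives the one-point block $\theta(e^{zL_{-1}}w)$, where the exponential is taken on $\cF(W)$. Hence $\theta\in\cF(W_1\boxtimes W_2)^*$ gives a two-point block
\[
f_\theta(w_1,w_2)=\theta\bigl(e^{z_2L_{-1}}\cY(w_1,z_{12})w_2\bigr).
\]
This series converges for every value of $\log z_{12}$. The map $\theta\mapsto f_\theta$ is injective, because the coefficients of $\cY$ span $W_1\boxtimes W_2$.

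\begin{lem}\label{two}
For $\theta\in\cF(W_1\boxtimes(W_2\boxtimes W_3))^*$, we have $\cY_2^*f_\theta=\cY_1^*f_{\theta\circ\mathcal A}$.
\end{lem}

\begin{proof}
It suffices to compare values at $z=(3,2,0)$. The left side is the double series $\theta(\cY(w_1,s)\cY(w_2,su)w_3)$ at $(s,u)=(3,2/3)$, summed first over the powers of $s$.

Each power of $s$ involves $\theta$ on only one conformal weight space. Its coefficient therefore lies in the Banach space of series in complex powers of $u$, and boundedly many powers of $\log u$, that converge absolutely at $u=2/3$. As in Lemma~\ref{sew}, \eqref{red} gives an equation $s\,\partial_sc=Ac$, where $A$ is polynomial in $s$, $u^{\pm1}$ and $(1-u)^{-1}$. By Frobenius's theorem the double series converges absolutely, so we may sum over the powers of $u$ first.

The same applies to the right side, which is $\theta\mathcal A(\cY(\cY(w_1,su)w_2,s)w_3)$ at $(s,u)=(2,1/2)$. After summing over the powers of $u$, the two series agree term by term by \eqref{assoc}.
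\end{proof}

\subsection{Asymptotics}
Now let the $W_j$ be split. For $\bl\in\Lambda^n$ put
\[
\Psi_\bl(z)=e^{\sum\lambda_jz_j}\prod_{j<k}z_{jk}^{\,b(\lambda_j,\lambda_k)}.
\]
A block $f$ is \emph{pure of weight $\bl$} if each $f(w)/\Psi_\bl$ is bounded in a region $r(z)\ge r_0$. We write $\epsilon_j$ for the $j$th coordinate vector of $\C^n$.

\begin{prop}\label{asym}
\begin{enumerate}
\item Every block is uniquely a finite sum of pure blocks of distinct weights.
\item If $f\neq0$ is pure of weight $\bl$, there is a nonzero functional $\xi$ on $\bigotimes\cF(W_j)$, supported on $\bigotimes\cF(W_j)_{\lambda_j}$, such that
\[
f(w)=\Psi_\bl(z)\bigl(\xi(w)+O(r(z)^{-1})\bigr).
\]
\item Suppose that each $e^{-\lambda z_j}f(w)$ grows at most polynomially along a line $z+i\mathbb R\epsilon_j$ with $r(z)$ large. Then all pure components of $f$ have $\lambda_j=\lambda$.
\end{enumerate}
\end{prop}

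\begin{proof}
\emph{Step 1: the equations at large distance.}
Lift a homogeneous basis of each $\cF(W_j)$ to adapted vectors. Let $\bff(z)$ be the vector of the values $f(e)$ on their tensor products $e$. Put $\delta_j=\max_{k\neq j}|z_{jk}|^{-1}$ and $\delta=\max_j\delta_j$.

By \eqref{B2} and \eqref{red}, we have $\max_g|f(g)|\le C|\bff|+C\delta\max_g|f(g)|$. So $f(w)=O(|\bff|)$ for small $\delta$, with a constant depending only on $w$. Applying \eqref{B2} once or twice gives
\begin{equation}\label{small}
f(w)=O(\delta_j|\bff|)\ \text{ if }w_j\in C_\chi(W_j),\qquad
f(w)=O(\delta_j^2|\bff|)\ \text{ if }w_j\in C^2_\chi(W_j).
\end{equation}
For $w_j\in C_2(W_j)$ we have used $(L_{-1}a)_{(0)}=0$. Let $D_j$ be the diagonal matrix of the weights in the $j$th factor. Combining \eqref{B1}, \eqref{adapted}, \eqref{B2} and Lemma~\ref{zero}, we obtain
\begin{align}
\partial_j\bff&=D_j\bff+O(\delta_j|\bff|),\label{E1}\\
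\partial_jf(e)&=\Bigl(\lambda_j+\sum_{k\ne j}\frac{b(\lambda_j,\lambda_k)}{z_{jk}}\Bigr)f(e)+O(\delta^2|\bff|)\qquad\text{for $e$ of weight $\bl$}.\label{E2}
\end{align}
From now on we work in the convex region $r(z)\ge r_0$, with $r_0$ large.

\emph{Step 2: growth in imaginary directions.}
Fix $j$, and let $\kappa$ be a real number different from the heights of the weights of $W_j$. Let $\cS^\pm_{j,\kappa}$ consist of the blocks for which $y(t)=e^{\kappa t}\bff(z+it\epsilon_j)$ stays bounded as $t\to\pm\infty$. By \eqref{E1} and Gronwall's inequality, these spaces do not depend on $z$.

We have $|y'-(\kappa+iD_j)y|\le\eta|y|$ with $\eta=O(r(z)^{-1})$. Write $y=y_<+y_>$, according as the height in the $j$th factor is less or greater than $\kappa$. Let $\gamma$ be the distance from $\kappa$ to these heights. Suppose that $f\in\cS^+_{j,\kappa}$, and put $N=\sup_{t\ge0}|y(t)|$. Variation of constants, from $\infty$ for $y_<$ and from $0$ for $y_>$, gives
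\[
|y_<(t)|\le\eta N/\gamma,\qquad |y_>(t)|\le|y(0)|+\eta N/\gamma\qquad(t\ge0).
\]
Hence $N\le2|y(0)|$. Arguing in the same way for $t\le 0$, we get
\begin{equation}\label{cone}
|\bff_<|\le\frac{C|\bff|}{r(z)}\ \text{ on }\cS^+_{j,\kappa},\qquad
|\bff_>|\le\frac{C|\bff|}{r(z)}\ \text{ on }\cS^-_{j,\kappa}.
\end{equation}
In particular $\cS^+_{j,\kappa}\cap\cS^-_{j,\kappa}=0$.

The subspace $\{\bff(z):f\in\cS\}$ depends algebraically on $z$, because $\mathcal M$ is algebraic. As a function of $z_j$ alone, it is a rational curve in a Grassmannian, so it has a holomorphic frame at $z_j=\infty$. By \eqref{E1}, the limiting subspace is stable under $D_j$. In this frame, the blocks are the solutions of a linear system whose matrix tends to the restriction of $D_j$ to that subspace. The limit is the same for $t\to+\infty$ and $t\to-\infty$.

We apply Perron's theorem on asymptotically constant systems \cite[Chapter~X, Section~11]{Ha}. It says that $\dim\cS^+_{j,\kappa}$ and $\dim\cS^-_{j,\kappa}$ are the numbers of eigenvalues of this restriction with imaginary part greater and less than $\kappa$, respectively. Therefore $\cS=\cS^+_{j,\kappa}\oplus\cS^-_{j,\kappa}$.

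By \eqref{cone}, the two projections increase $|\bff(z)|$ by at most a constant factor, uniformly in $z$. They therefore preserve all the spaces $\cS^\pm_{k,\kappa'}$, so the projections for different $(j,\kappa)$ commute. For each $j$, take one $\kappa$ between any two consecutive heights. We obtain a decomposition $f=\sum f_\bl$ with $|\bff_\bl|\le C|\bff|$. By \eqref{cone}, the coordinates of $\bff_\bl$ of weight other than $\bl$ are $O(|\bff_\bl|/r(z))$.

\emph{Step 3: the leading term.}
Let $v$ be the part of $\bff_\bl/\Psi_\bl$ of weight $\bl$. By Step~2, \eqref{E2} and the symmetry of $b$, we have $\partial_jv=O(r(z)^{-2}|v|)$. Integrate along the ray $z+s(n,\dots,2,1)$, on which $r=r(z)+s$. This shows that $v$ has a limit $\xi$ along the ray, with $|v(z)-\xi|\le C|\xi|/r(z)$. The limit does not depend on $z$, since two such rays stay a bounded distance apart. Together with \eqref{small}, this proves that $f_\bl$ is pure and satisfies (2).

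If $f_\bl\ne0$, then $|\Psi_\bl|\le C|\bff|$. Since $\hgt$ is injective, this gives (3). It also shows that a pure block is equal to one of its components, which completes (1) and (2).
\end{proof}

Let $\operatorname{lead}(f)$ be the sum of the functionals $\xi$ of the pure components of $f$. The map $\operatorname{lead}$ is injective, and it is natural in the $W_j$. By injectivity, translating all the points by $a$ multiplies a pure block of weight $\bl$ by $e^{a\sum\lambda_j}$.

\begin{lem}\label{closed}
The fusion product of two separable modules is separable.
\end{lem}

\begin{proof}
Apply Lemma~\ref{point} to the two modules. The injection $\theta\mapsto f_\theta$ takes the action of $e^{aL_{-1}}$ to translation, which is diagonalizable on $\cS$. So $L_{-1}$ is diagonalizable on the fibre of $\overline{W_1\boxtimes W_2}$ at every very general point. Hence it is semisimple on the generic fibre.
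\end{proof}

\subsection{Tensor structure}
For $W_1,W_2\in\cC$, define
\[
J\colon\cF(W_1)\otimes\cF(W_2)\to\cF(W_1\boxtimes W_2),\qquad\theta\circ J=\operatorname{lead}(f_\theta).
\]
This map is natural, surjective and graded. It is compatible with the unit isomorphisms, because $f_\theta(\mathbf 1,w)=\theta(e^{z_2L_{-1}}w)$ and $f_\theta(w,\mathbf 1)=\theta(e^{z_1L_{-1}}w)$.

\begin{prop}\label{lax}
We have $\cF(\mathcal A)\circ J\circ(J\otimes1)=J\circ(1\otimes J)$.
\end{prop}

\begin{proof}
By Lemma~\ref{two}, it suffices to prove
\[
\operatorname{lead}(\cY_2^*f)=\operatorname{lead}(f)\circ(1\otimes J),\qquad
\operatorname{lead}(\cY_1^*f)=\operatorname{lead}(f)\circ(J\otimes1)
\]
for two-point blocks $f$. We prove the first formula by letting $z_1\to+\infty$. The second follows in the same way by letting $z_3\to-\infty$.

We may assume that $f$ is pure of weight $(\lambda,\sigma)$, with leading term $\xi$. Put $h=\cY_2^*f$, and fix $z_2,z_3$ with $\re z_{23}$ large. On a half-plane $\re z_1\gg0$, consider the Banach space of bounded continuous functions of $z_1$ that have a limit as $z_1\to+\infty$ along the real axis. It contains $e^{-\lambda z_1}z_1^{-b(\lambda,\sigma)}f(w)$ for every $w$. The proof of Lemma~\ref{sew} applies in this space. It shows that $e^{-\lambda z_1}z_1^{-b(\lambda,\sigma)}h(w)$ is bounded on the half-plane, and that its limit can be taken term by term:
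\begin{equation}\label{lim}
\lim_{z_1\to+\infty}e^{-\lambda z_1}z_1^{-b(\lambda,\sigma)}h(w_1,w_2,w_3)=f_{\xi(w_1,-)}(w_2,w_3).
\end{equation}

By Proposition~\ref{asym}(3) and translation, the pure components $h_{\mu\nu}$ of $h$ have weights $(\lambda,\mu,\nu)$ with $\mu+\nu=\sigma$. Let $\xi_{\mu\nu}$ be their leading terms. Observe that $e^{-\lambda z_1}z_1^{-b(\lambda,\sigma)}\Psi_{(\lambda,\mu,\nu)}$ tends to $\Psi_{(\mu,\nu)}(z_2,z_3)$. By Proposition~\ref{asym}(2) and Montel's theorem, the functions $e^{-\lambda z_1}z_1^{-b(\lambda,\sigma)}h_{\mu\nu}(w)$ converge along a common sequence $z_1\to+\infty$, locally uniformly in $(z_2,z_3)$. Their limits have the form
\[
\Psi_{(\mu,\nu)}(z_2,z_3)\bigl(\xi_{\mu\nu}(w)+O(1/\re z_{23})\bigr).
\]
For fixed $w_1$ these limits are blocks for $W_2,W_3$, since the terms of \eqref{B2} involving $z_1$ tend to zero. They are therefore the pure components of the right side of \eqref{lim}. Hence $\sum\xi_{\mu\nu}(w_1,w_2,w_3)=\xi(w_1,J(w_2\otimes w_3))$.
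\end{proof}

Rigidity now forces $J$ to be injective. For $X\in\cC$, use surjectivity to choose $\sum x_i\otimes x^i\in\cF(X)\otimes\cF(X^*)$ with image $\cF(\mathrm{coev})(1)$ under $J$. Proposition~\ref{lax} and the zigzag identity give $\sum x_i\,\cF(\mathrm{ev})J(x^i\otimes x)=x$. By Proposition~\ref{lax} again, the map
\[
\cF(X\boxtimes Y)\to\cF(X)\otimes\cF(Y),\qquad p\mapsto\sum_ix_i\otimes\cF(\mathrm{ev}\boxtimes1)J(x^i\otimes p),
\]
with the associator suppressed, is a left inverse of $J$.

Thus $\cF$ is a tensor functor. It is right exact and commutes with duality, so it is exact. It is faithful because $\mathrm{ev}\colon X^*\boxtimes X\to V$ is surjective for $X\ne0$. The weights of objects are closed under addition and negation, so they exhaust $\Lambda$. Moreover, $\Lambda$ is generated by the weights of the generators of $\cC$, so it is a lattice.

\subsection{Braiding}
Let $f$ be a pure two-point block of weight $(\lambda,\mu)$ with leading term $\xi$. Then $v=\bff/\Psi_{(\lambda,\mu)}$ is a function of $x=z_{12}$, which we continue to $|\arg x|<\pi$. We claim that
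\begin{equation}\label{vert}
v(x+it)\to\xi\qquad\text{as }t\to\pm\infty,\text{ for every }x\in\C.
\end{equation}
Estimate \eqref{E1} holds on every branch, so $v'=(D_1-\lambda)v+O(|v|/|x|)$. Since $v$ is bounded on a right half-plane, Gronwall's inequality shows that the translates $v(\,\cdot+it)$ are bounded on each compact set for large $|t|$. Any limit of them solves $v'=(D_1-\lambda)v$ and equals $\xi+O(1/\re x)$ on a right half-plane. The nonzero eigenvalues of $D_1-\lambda$ are not real, so boundedness on vertical lines forces the limit to be constant. This proves \eqref{vert}.

Now let $\xi$ be a functional on $\cF(W_2)\otimes\cF(W_1)$ supported in weight $(\mu,\lambda)$, and put $\theta=\xi\circ J^{-1}$. Then $f_\theta$ is pure. By \eqref{braid},
\[
f_{\theta\circ c}(w_1,w_2)=\theta\bigl(e^{z_1L_{-1}}\cY(w_2,e^{\pi i}z_{12})w_1\bigr).
\]
Take $z_{12}=r_0-it$ with $t\to+\infty$. Then $e^{\pi i}z_{12}=-r_0+it$, with argument tending to $\pi/2$. So \eqref{vert} for $f_\theta$ gives
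\[
f_{\theta\circ c}(w_1,w_2)=\Psi_{(\lambda,\mu)}\bigl(q(\lambda,\mu)\,\xi(w_2\otimes w_1)+o(1)\bigr).
\]
The pure components of $f_{\theta\circ c}$ have weights $(\lambda-\nu,\mu+\nu)$. Along this line such a component, if nonzero, has size $|\Psi_{(\lambda,\mu)}|\,e^{-t\hgt\nu+O(\log t)}$. Hence there is no component with $\nu<0$, and the component with $\nu=0$ has leading term $q(\lambda,\mu)\,\xi\circ P$. Since $\operatorname{lead}(f_{\theta\circ c})=\xi\circ J^{-1}\cF(c)J$, this completes the proof of Theorem~\ref{fibre}.

\section{Quantum group dual}\label{s:dual}

From here on we use only Theorem~\ref{fibre}. We suppress $J$, and we let $W$ be the direct sum of the generators $W_1,\dots,W_m$.

\subsection{The Hopf algebra $B$}
If $\phi$ is a matrix coefficient of some $\cF(Y)$, then $(1\otimes\phi)\Theta$ and $(\phi\otimes1)\Theta$ are natural endomorphisms of $\cF$. Let $B$ and $B^\vee$ be their respective spans. Write $\Delta$ for the action of a natural endomorphism on a tensor product. The hexagon axioms read
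\begin{equation}\label{hex}
(\Delta\otimes1)\Theta=\sum_{\nu,\mu}(\Theta_\nu)_{13}(K_\nu)_2(\Theta_\mu)_{23},\qquad
(1\otimes\Delta)\Theta=\sum_{\nu,\mu}(\Theta_\nu)_{13}(K_{-\nu})_2(\Theta_\mu)_{12}.
\end{equation}
They show that $B$ and $B^\vee$ are connected graded algebras, generated by the elements that come from matrix coefficients of the $W_k$. In particular, \emph{$B$ has finitely many generators, and the degree of each is a difference of two weights of some $W_k$.} So each $B_\nu$ is finite-dimensional, and $\Theta_\nu$ is the canonical element of a perfect pairing between $B_\nu$ and $B^\vee_{-\nu}$. In these terms, \eqref{hex} is \eqref{cop}.

Every finite-dimensional graded $B$-module is a subquotient of some $\cF(X)$. Indeed, this holds for the one-dimensional modules $\C_\lambda$, and hence for the shifts $\C_\lambda\otimes\cF(X)$. Since $B$ acts faithfully on $\cF$, it then holds for the shifts of the truncations $B/B_{>\nu}$. Every finite-dimensional graded module is a quotient of a sum of these. The same argument applies to $B^\vee$.

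Consequently $H^\pm$ act faithfully on $\cF$, and \eqref{cop} makes them bialgebras. Also, the defining condition of $\cZ(B)$ holds for $\cF(Y)$, because it holds when $M=\cF(X)$. Thus $\cF$ lifts to a braided tensor functor $\Phi\colon\cC\to\cZ(B)$ satisfying Theorem~\ref{main}(1).

By Tannakian reconstruction \cite[Section~5.4]{EGNO}, $\cC$ is the category of finite-dimensional comodules over the Hopf algebra $A$ of matrix coefficients of $\cF$. The antipode $S$ of $A$ is bijective.

\begin{lem}\label{noeth}
The algebra $A$ is left noetherian.
\end{lem}

\begin{proof}
We argue as in \cite[Chapter~I.8]{BG}. The algebra $A$ is generated by the coefficients $t_a$, $a=(i,j)$, of $\cF(W)$ in a basis of weights $\lambda_i$. Put $\varphi(a)=\hgt(\lambda_i-\lambda_j)$. Since $PQ\Theta$ is a comodule map,
\[
t_at_{a'}\in\C^\times t_{a'}t_a+\sum\C\,t_{d'}t_d,
\]
where the sum is over pairs with $\varphi(d)=\varphi(a)-s$ and $\varphi(d')=\varphi(a')+s$ for some $s>0$.

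Give $t_a$ the degree $N-\varphi(a)^2$, with $N$ large. If $\varphi(a)\le\varphi(a')$, every term of the sum has smaller degree than $t_at_{a'}$. We may replace the degrees by positive integers satisfying the same finitely many strict inequalities. The associated graded algebra is then a quotient of a skew polynomial ring, so it is noetherian, and so is $A$.
\end{proof}

\subsection{Surjectivity}
We prove Theorem~\ref{main}(2). Let $A'$ be the Hopf algebra of matrix coefficients of $\cZ(B)$, and let $\bar A\subset A'$ be the image of $A$. We must show that $\bar A=A'$. The idea is that the Gauss decomposition makes the inclusion birational.

Let $\cE$ be the convolution algebra $(H^-\otimes H^+)^*$. The formula $a(v\otimes u)=a(vu)$ embeds $A'$ in $\cE$ as a subalgebra. For $Y\in\cZ(B)$, choose a basis of weights $\lambda_1\ge\lambda_2\ge\cdots$, and let $T_Y=(t_{ij})$ be the matrix of coefficients. Over $\cE$, it is the product of its restrictions to $H^-$ and $H^+$. These are triangular, with the characters $e^{\lambda_i}$ on the diagonal. Thus
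\[
T_Y=N_Y^-D_YN_Y^+,\qquad D_Y=\operatorname{diag}(e^{\lambda_i}\otimes e^{\lambda_i}),
\]
where $N_Y^-$ is lower unitriangular and $N_Y^+$ is upper unitriangular. By \eqref{cop}, the $(i,j)$ entry of $N_Y^+$ is the functional $\tau u\mapsto t_{ij}(u)$ on $H^+$, where $\tau\in\mathbb T$ and $u\in B$. The corresponding entry of $N_Y^-$ is the functional $v\tau\mapsto t_{ij}(v)$ on $H^-$.

The algebras $B$ and $B^\vee$ act faithfully on $\cF$, and every element of $\Lambda$ is a weight. So the entries of $N_Y^\pm$ and $D_Y$ are linear combinations of the corresponding entries for objects $\Phi(X)$. The leading principal submatrices of $T_{\Phi(X)}$ are invertible over $\cE$. By Gaussian elimination, the entries of $N^\pm_{\Phi(X)}$ and $D_{\Phi(X)}$ are polynomials in the entries of $T_{\Phi(X)}$ and of these inverses.

Call a finitely generated left $\bar A$-module \emph{small} if its Krull dimension is less than that of $\bar A$. This makes sense by Lemma~\ref{noeth}. Small modules are closed under subquotients and extensions. Moreover, the cokernel of an injective endomorphism of $\bar A^k$ is small \cite[6.2.4 and 6.3.9]{MR}. Put
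\[
\cE_0=\{x\in\cE:(\bar Ax+\bar A)/\bar A\text{ is small}\}.
\]
This is a subring containing $\bar A$. For products, note that $(\bar Axy+\bar Ay+\bar A)/(\bar Ay+\bar A)$ is a quotient of $(\bar Ax+\bar A)/\bar A$. If a $k\times k$ matrix $m$ over $\bar A$ is invertible over $\cE$, then $\bar A^km^{-1}/\bar A^k\cong\bar A^k/\bar A^km$ is small, so the entries of $m^{-1}$ lie in $\cE_0$. We conclude that all entries $t_{ij}$ of $T_Y$ lie in $\cE_0$.

Consider the left ideal
\[
\mathfrak a=\{a\in\bar A: a\,t_{ij}\in\bar A\text{ for all }i,j\}.
\]
The module $\bar A/\mathfrak a$ is small, so $\mathfrak a\ne0$. For $a\in\mathfrak a$, we have $\sum a_1t_{ik}\otimes a_2t_{kj}\in\bar A\otimes A'$ in Sweedler's notation. Multiplying on the right by $1\otimes S(t_{jl})$ and summing over $j$ gives $\sum a_1t_{il}\otimes a_2\in\bar A\otimes A'$. Thus $\Delta(\mathfrak a)\subset\mathfrak a\otimes\bar A$. It follows that $\mathfrak a$ contains an element $a$ with counit $1$, and then $1=\sum S^{-1}(a_2)a_1\in\mathfrak a$. Hence all $t_{ij}$ lie in $\bar A$, as required.

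\subsection{Transparent objects and the equivalence}
The double braiding acts by
\begin{equation}\label{mon}
(Q\Theta_{21}Q^{-1})\cdot Q^2\cdot\Theta.
\end{equation}
With respect to the weight in the first tensor factor, the outer terms are unipotent of opposite triangular types and the middle term is block diagonal. A factorization of this kind is unique. So $B$ and $B^\vee$ act trivially on transparent objects.

The subobject $X^{\tr}$ is the intersection of the kernels of the morphisms $X\to X\boxtimes Y\boxtimes Y^*$ that correspond to $c_{Y,X}c_{X,Y}-1$. By exactness, $\cF(X^{\tr})$ consists of those $x$ for which \eqref{mon} fixes $x\otimes y$ for all $Y$ and all $y\in\cF(Y)$. Hence $\Hom(\C,\Phi X)=\cF(X^{\tr})_0$, and Theorem~\ref{main}(3) follows by duality.

Assume now that every transparent object is a sum of copies of $V$. Then $\Phi$ is fully faithful by (3).

\begin{prop}\label{simple}
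If $X$ is simple, then so is $\Phi(X)$.
\end{prop}

\begin{proof}
Put $M=\cF(X)$. Apply matrix coefficients of $\cF(Y)$ to the double braiding on $\cF(Y)\otimes M$, for all $Y\in\cC$. Let $U\subset\End(M)$ be the algebra generated by the resulting operators. These operators span the images of morphisms $Y^*\boxtimes Y\to X\boxtimes X^*$. So $U$ is an $A$-comodule algebra, and the action $U\otimes M\to M$ is a comodule map. Subobjects of $\Phi(X)$ are stable under $U$, so it suffices to prove that $M$ is a simple $U$-module.

First we show that $\End_U(M)=\C$. Let $\psi\ne0$ be a $U$-endomorphism, homogeneous of degree $\nu$. Conjugation by $1\otimes(\psi+s)$, for a general scalar $s$, fixes \eqref{mon}. By uniqueness it fixes each of the three terms. Therefore $q(\nu,-)^2=1$, and $\psi$ commutes with $B^\vee$ and with $K_{-\mu}B_\mu$ for all $\mu$. This says that $\C_\nu$ is a transparent object of $\cZ(B)$ and that $\psi$ is a morphism $\Phi(X)\otimes\C_\nu\to\Phi(X)$. By duality, the transparent part of ${}^*X\boxtimes X$ has a nonzero vector of weight $\nu$. So $\nu=0$, and $\psi$ is a scalar because $\Phi$ is full.

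Next we show that some $M^l$ is free over $U$, following \cite{Sk}. Let $n/l$ be the largest of the ratios $\dim(M/\mathfrak nM)/\dim(U/\mathfrak n)$ over the maximal ideals $\mathfrak n$ of $U$, and fix an $\mathfrak n$ that attains it. Then $N=M^l$ has $n$ generators $e_i$, and they form a basis of $N/\mathfrak nN$ over $U/\mathfrak n$. Let $I$ be the two-sided ideal generated by the coefficients of all relations $\sum a_ie_i=0$. Then $I\subset\mathfrak n$, and $N/IN$ is free over $U/I$ with basis $e_i$.

Write $\rho$ for the coactions. Since $S$ is bijective, the $\rho(e_i)$ generate $N\otimes A$ over $U\otimes A$. Their images generate $(N/IN)\otimes A$, which is free of rank $n$ over $(U/I)\otimes A$. This ring is left noetherian by Lemma~\ref{noeth}, so the images form a basis. Applying $\rho$ to a relation now gives $\rho(a_i)\in I\otimes A$. Hence $I$ is a subcomodule of $U$, and $IM$ is a proper subcomodule of $M$. As $X$ is simple, $IM=0$. So $I=0$ and $M^l\cong U^n$.

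Comparing endomorphism rings gives $\mathrm{Mat}_n(U^{\mathrm{op}})\cong\mathrm{Mat}_l(\C)$. Thus $U$ is a simple algebra, and $M$ is a simple module because $\End_U(M)=\C$.
\end{proof}

By Proposition~\ref{simple}, a simple subobject of any $\Phi(X)$ is isomorphic to some $\Phi(X_0)$. By fullness, it comes from a subobject of $X$. Induction on length shows that the image of $\Phi$ is closed under subquotients. Together with (2), this proves Theorem~\ref{main}(4).

\subsection{Identification of $B$}
We prove Theorem~\ref{ident}. Let $F\in B^\vee_{-\alpha}$ be primitive. Since it commutes with the braiding,
\[
[\Theta_\beta,F\otimes1]=(K_\alpha\otimes F)\Theta_{\beta-\alpha}-\Theta_{\beta-\alpha}(K_{-\alpha}\otimes F).
\]
Pairing the second factor with a primitive element $E\in B_\beta$ gives
\begin{equation}\label{EF}
[E,F]=\langle E,F\rangle(K_\alpha-K_{-\alpha}).
\end{equation}

We show by induction on $\nu$ that $B_\nu$ and $B^\vee_{-\nu}$ are spanned by products of primitive elements. This is legitimate because only finitely many degrees occur below any bound. By duality, it suffices to show that no nonzero primitive element of degree $\pm\nu$ is decomposable.

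By the induction hypothesis, the primitive elements of lower degrees have homogeneous dual bases $E_i$, $F_i$, say of degrees $\pm\alpha_i$. The decomposable elements of degree $\pm\nu$ are exactly the elements of that degree in the subalgebras $B^+=\langle E_i\rangle$ and $B^-=\langle F_i\rangle$.

\emph{Case (1).} Each $E_i$ is indecomposable, so $\alpha_i$ is a difference of two weights of some $W_k$. Hence $q_i=q(\alpha_i,\alpha_i)$ is not a root of unity. By \eqref{EF}, the elements $E_i,F_i,K_{\alpha_i}$ define an action of $U_v(\mathfrak{sl}_2)$, with $v^2=q_i$, on each $\cF(X)$. Its finite-dimensional representation theory gives homomorphisms $\alpha_i^\vee\colon\Lambda\to\Z$ satisfying \eqref{cartan}. It also shows that the reflections $\lambda\mapsto\lambda-\alpha_i^\vee(\lambda)\alpha_i$ permute the weights of $W$. These weights generate $\Lambda$, so the reflections generate a finite group.

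For $j\ne i$, \eqref{EF} says that $F_j$ is a highest weight vector for the adjoint action of this $U_v(\mathfrak{sl}_2)$ on the finite-dimensional space $\End\cF(X)$. It is nonzero for some $X$. Therefore $\alpha_i^\vee(\alpha_j)\le0$, and the quantum Serre relation $\operatorname{ad}(F_i)^{1-\alpha_i^\vee(\alpha_j)}F_j=0$ holds. The same argument with the opposite coproduct gives the Serre relations for the $E_i$.

For an invariant inner product, the $\alpha_i$ have pairwise nonpositive products and lie in an open half-space. So they are linearly independent, and $(\Lambda,\alpha_i,\alpha_i^\vee)$ is a based root datum. By the theorem of Lusztig and Rosso in Section~\ref{s:dj}, the pairing of $B^+$ with $B^-$ is nondegenerate. A primitive decomposable element of degree $\pm\nu$ lies in the radical of this pairing, so it vanishes.

This completes the induction. Since $B$ is finitely generated, it equals $B^+$ for large $\nu$. Hence $\cZ(B)=\cC_G(q)$, where $G$ is the group of the resulting root datum.

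\emph{Case (2).} The Nichols algebra of the span of the $E_i$ is a quotient of $B^+$, so it is finite-dimensional. By Kharchenko's theorem \cite{Kh}, $q(\beta,\beta)$ is then a root of unity for the degree $\beta$ of each of its Poincar\'e--Birkhoff--Witt generators. These degrees include $\alpha_i$, and they include $\alpha_i+\alpha_j$ for $i\neq j$ unless $q(\alpha_i,\alpha_j)^2=1$. So all the $q(\alpha_i,\alpha_j)$ are roots of unity.

The dual of $B^+$ therefore has a bosonization by a finite abelian group. Angiono's theorem \cite{An} states that a finite-dimensional complex pointed Hopf algebra with abelian group of group-likes is generated by group-like and skew-primitive elements. Thus the dual of $B^+$ is generated by primitive elements. Equivalently, no nonzero primitive element of $B^+$ is decomposable in $B^+$. The same holds for $B^-$. This completes the induction, and the proof of Theorem~\ref{ident}.

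\section{Examples}\label{s:ex}

\subsection{The generic Virasoro VOA}
Let $V$ be the Virasoro VOA of central charge $13-6(t+t^{-1})$, with $t\notin\Q$. Then $R=\C[\omega]$. By \cite{CJORY}, its $C_1$-cofinite modules form a semisimple rigid category with $\mathfrak{sl}_2\times\mathfrak{sl}_2$ fusion rules. The category is generated by the simple modules of conformal weights $h_{2,1}$ and $h_{1,2}$ in the Kac table.

The null vectors of these two modules give $L_{-1}^2=t\omega$ and $L_{-1}^2=t^{-1}\omega$ on their quotients by $C_2$. By Lemma~\ref{closed}, all objects are separable. The lattice $\Lambda$ has the basis $\lambda=\sqrt{t\omega}$, $\tilde\lambda=\lambda/t$. On $\cF(W)$, the operator $\ell^\mu_{(0)}$ acts as $(d\mu/d\omega)L_{-1}$. Lemma~\ref{zero} therefore gives
\[
b(\lambda,\lambda)=\frac t2,\qquad b(\tilde\lambda,\tilde\lambda)=\frac1{2t},\qquad b(\lambda,\tilde\lambda)=\frac12.
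\]

The only transparent simple object is $V$. Indeed, $h_{r+1,s}-h_{r,s}-h_{2,1}=\frac12\bigl((r-1)t-(s-1)\bigr)$ is not an integer for $r>1$, and the case $s>1$ is symmetric. Theorems~\ref{main} and~\ref{ident} thus give an equivalence with some $\cC_G(q)$. The simple roots of $G$ lie among $\pm2\lambda$ and $\pm2\tilde\lambda$. Both directions occur, since the two generators become simple objects of dimension two. So $G=SL_2\times SL_2$.

This recovers the correspondence of \cite{Ko} without computing a $6j$-symbol. The double braiding of the two generators is $q(\lambda,\tilde\lambda)^2=-1$, in agreement with $h_{2,2}-h_{2,1}-h_{1,2}=-\frac12$. This sign should be inserted in \cite[Theorem~1.2]{Ko}, where the two factors are taken to braid trivially.

\subsection{Affine VOAs}
Let $V=V^k(\mathfrak g)$, with $\mathfrak g$ simple and $k+h^\vee\notin\Q_{\ge0}$. Then $R=\C[\mathfrak g]$, and the $C_1$-cofinite modules form a tensor category \cite{KL,Mc}. For each such module $W$, the $R$-module $\overline W$ is a quotient of $\C[\mathfrak g]\otimes M$ for some finite-dimensional $\mathfrak g$-module $M$. By the Sugawara formula, $L_{-1}$ acts at the point $x\in\mathfrak g$ as $x/(k+h^\vee)$. A general $x$ is semisimple, so $W$ is separable. Theorem~\ref{main} therefore applies to every finitely generated tensor subcategory, including the non-semisimple ones at rational levels.

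\end{document}
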